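\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Lh}{\widehat{L}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\gp}{\mathrm{gp}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
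\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\title[Non-existence of toroidal compactifications]{Non-existence of toroidal compactifications of Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be the ring of functions regular away from one closed point of a smooth projective curve over $\F_q$. For $A=\F_q[T]$, Fukaya, Kato and Sharifi used the poles of torsion points to construct toroidal compactifications of Drinfeld modular schemes, and they announced an extension to general $A$.

We prove that such compactifications exist only if $A\cong\F_q[T]$ or the rank is at most two. This holds at every full level $N\in A\setminus\F_q$, on the generic fiber and on every fiber away from $N$.

When $\Spec A$ is a hyperbolic curve, we also prove a form of Murphy's law. Given any projective variety over $\overline{\F}_q$, every normal crossings compactification in sufficiently large rank contains, after log blow-ups, a resolution of singularities of that variety as a boundary stratum.
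\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main theorems and applications}
Throughout, $C$ is a smooth projective geometrically connected curve of genus $g_C$ over $\F_q$, with function field $F$ and a chosen closed point $\infty$. We write $A$ for the ring of functions regular outside $\infty$. For $N\in A\setminus\F_q$, the moduli scheme $\cM^d_N$ of Drinfeld modules of rank $d$ with full level $N$ structure is smooth and affine of relative dimension $d-1$ over $A[1/N]$ \cite{Drinfeld}. Let $k$ be a separably closed field over $A[1/N]$, and put
\[
X=\cM^d_N\otimes_{A[1/N]}k,\qquad n=d-1 .
\]

The study of cycles and Hecke operators on Drinfeld modular varieties calls for regular models. At primes dividing the level, regularity is due to Drinfeld, and Kondo and Yasuda \cite{KY} extended it to a large class of quotients. These results hold for every $A$, but the models are not proper.

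The Satake compactification exists for every $A$ \cite{Kapranov,Pink2,HY}, and is singular in general. Pink \cite{Pink1}, using ideas of Fujiwara, outlined a finer compactification governed by the torsion points. For $A=\F_q[T]$, Fukaya, Kato and Sharifi \cite{FKS} carried this out and proved that the resulting spaces are log regular. They announced a sequel treating general $A$ by reduction to $\F_q[T]$ \cite[1.1.1]{FKS}. We show that log regularity fails for every other $A$ in every rank $d\ge3$.

So as not to depend on one particular construction, we use a weak definition.

\begin{defn}\label{def:toroidal}
A \emph{log regular compactification} of $X$ is a normal proper $k$-scheme $\Xb$, containing $X$ as a dense open subscheme, such that the \'etale sheaf $\sM$ of functions invertible on $X$ is an fs log regular log structure. We call it \emph{toroidal} if each point $\frc\in\Xb$ satisfies at least one of the following conditions.
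\begin{enumerate}
\item[(a)] The image of $\cO(X)^\times$ has finite index in $(\sM^\gp/\cO^\times)_{\bar\frc}$.
\item[(b)] Some affine open subscheme of $\Xb$ contains both $X$ and $\frc$.
\end{enumerate}
\end{defn}

The ratios of nonzero $N$-torsion points are units on $X$. So (a) holds if powers of the local toric coordinates are, up to local units, monomials in these ratios. Condition (b) holds if there is a finite morphism from $\Xb$ to a toric variety which sends $X$ into the torus. Thus (b) covers any construction by cone decompositions and normalization.

\begin{thm}\label{thm:A}
The variety $X$ has a toroidal compactification if and only if $A\cong\F_q[T]$ or $d\le2$.
\end{thm}

The ``if'' part is known, and the new assertion is the ``only if'' part. Log regularity passes to the generic fiber and to separable extensions of the base field, so we obtain the following.

\begin{cor}
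Let $A\not\cong\F_q[T]$ and $d\ge3$. Consider the finite morphism from $\cM^d_N$ to a torus over $A[1/N]$ given by the ratios of nonzero $N$-torsion points. There is no complete fan for which the normalization of the associated toric scheme in $\cM^d_N$ is log regular with respect to its boundary.
\end{cor}

One may still hope to repair the construction by some further explicit blow-ups. Our second theorem shows what any such repair must contain.

An \emph{snc pair} $(\Xb,D)$ is a regular proper $k$-scheme with a strict normal crossings divisor. Its \emph{strata} are the irreducible components of intersections of components of $D$. A \emph{log modification} is a morphism of snc pairs which is a composite of log blow-ups. A \emph{normal crossings model} of $X$ is an snc pair together with a birational morphism $\Xb\setminus D\to X$. Compactifications of $X$ with strict normal crossings boundary are examples.

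\begin{thm}\label{thm:B}
Suppose $2g_C-2+\deg\infty>0$. Let $Y$ be an integral projective variety of positive dimension over $\overline\F_q$, and let $Y_0\subsetneq Y$ be closed. There is an integer $d_0$ such that the following holds for all $d\ge d_0$, all $N$, and all algebraically closed $k$.

Every normal crossings model of $X$ has a log modification with a stratum $S$ which admits a birational morphism $S\to Y_k$, such that the inverse image of $Y_0$ is a strict normal crossings divisor.
\end{thm}

Since $S$ is smooth and proper, it is a resolution of singularities of $Y_k$.

\begin{cor}\label{cor:C}
Fix one ring $A$ with $2g_C-2+\deg\infty>0$. The following are equivalent.
\begin{enumerate}
\item For infinitely many $d$, there are $N$ and an algebraically closed $k$ for which $X$ has a normal crossings model.
\item Every pair $(Y,Y_0)$ as above admits a birational morphism $S\to Y$ from a smooth proper variety, such that the inverse image of $Y_0$ is a strict normal crossings divisor.
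\end{enumerate}
\end{cor}

Thus compactifying the Drinfeld modular varieties of a single curve is as hard as weak resolution of singularities in characteristic $p$. Proofs of resolution have recently been announced; see \cite{Tian} and the account in \cite{Report}. We do not use them. Resolution would supply normal crossings models, and Theorems~\ref{thm:A} and~\ref{thm:B} would then apply to those models.

\subsection{Outline of proof}
Near a deepest cusp, a Drinfeld module is the quotient of a rank one module $\psi$ by a lattice of rank $n$. The sizes of the lattice vectors define a norm on $F^n$. For each theorem we choose one such norm and build from it a valuation on the function field of a component of $X$. The common tool is that Tate uniformization at this valuation extends to a neighborhood of its center on \emph{any} normal crossings model (Proposition~\ref{prop:Tate}).

For Theorem~\ref{thm:A}, we use an element of $F$ that cannot be approximated by $A$ to within distance less than one at $\infty$. Such an element exists exactly when $A\not\cong\F_q[T]$. It gives a weighted coordinate system on the space of lattices in which one coordinate can vanish while every lattice vector keeps its size. Near such a point, the sizes of units generate a proper subgroup of the group of all sizes. This is incompatible with Definition~\ref{def:toroidal}.

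For Theorem~\ref{thm:B}, we construct a norm whose stabilizer in the congruence subgroup acts by translations $y\mapsto y+\Mt w$ with $w\in\F_q^m$. The leading part of $\det\Mt$ vanishes on a prescribed hypersurface $Z$. Wild ramification makes the invariant volume form grow towards $Z$ on the quotient, and this forces $Z$ to appear as a stratum. The last step is a local version of the principle that the maximum locus of a pluricanonical form lies in the skeleton, due to Kontsevich--Soibelman, Musta\c{t}\u{a}--Nicaise \cite{MN} and Temkin \cite{Temkin}. The statement is in the spirit of Vakil's Murphy's law \cite{Vakil}, and of the universality that Lafforgue \cite{Lafforgue} met in compactifications related to shtukas.

\subsection{Organization}
Section~\ref{sec:norms} attaches a Banach algebra to a valuation on an snc pair. Section~\ref{sec:frames} introduces coordinates on spaces of lattices, and Section~\ref{sec:Tate} treats Tate uniformization. The lattice for Theorem~\ref{thm:A} is built in Section~\ref{sec:Euclid}. The lattice for Theorem~\ref{thm:B} is built in Section~\ref{sec:stabilizer}, and its invariants are computed in Section~\ref{sec:volume}. The theorems are proved in Section~\ref{sec:proof}. Theorem~\ref{thm:A} does not use Sections~\ref{sec:stabilizer} and~\ref{sec:volume}.

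\section{Monomial norms}\label{sec:norms}

Absolute values on $k$-algebras are non-archimedean and trivial on $k$. We use the following facts on log blow-ups \cite{Kato}, \cite[\S\S4--5]{Niziol}. They are proper, and are isomorphisms where the log structure is trivial. They induce surjections on the stalks of $\sM^\gp/\cO^\times$. Every log regular proper $k$-scheme is dominated, through log blow-ups, by an snc pair.

\subsection{Pointed algebras}
Let $K$ be a complete valued field over $k$.

\begin{defn}
A \emph{pointed algebra} over $K$ is a $k$-algebra $B$, complete for a multiplicative norm, with a $k$-homomorphism $\pi:B\to K$, such that $|\pi(h)|\le|h|$ for all $h$, and every $h\ne0$ with $|\pi(h)|=|h|$ is a unit.
\end{defn}

Conversely, every unit satisfies $|\pi(h)|=|h|$. The ring $B$ is a domain, and $B^\circ=\{h:|h|\le1\}$ is local. We write $K_B$ for the completed fraction field of $B$. A closed subfield of $K$ containing $k$ is a pointed algebra.

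\subsection{The algebra at a center}\label{sec:center}
Let $(\Xb,D)$ be an snc pair and let $P\in(\Xb\setminus D)(K)$. Let $\frc\in\Xb$ be the center of $P$, and let $z_1,\dots,z_s\in\cO_\frc$ be equations of the components of $D$ through $\frc$. We call the pair \emph{adapted to $P$} if the numbers $\log|z_i(P)|$ are linearly independent over $\Q$.

\begin{lem}\label{lem:adapted}
Let $u_0,\dots,u_b$ be units on $\Xb\setminus D$. After a log modification, $(u_0:\dots:u_b)$ is a morphism on $\Xb$ and the pair is adapted to $P$.
\end{lem}

\begin{proof}
First blow up the fractional ideal $(u_0,\dots,u_b)$ and pass to an snc pair. Next take a basis of the group of $\beta\in\Z^s$ with $|z^\beta(P)|=1$. For each $\beta=\beta^+-\beta^-$ in this basis, blow up the monomial ideal given near $\frc$ by $(z^{\beta^+},z^{\beta^-})$, and pass to an snc pair again. Now all the $z^\beta$ are units at the new center. Each new boundary equation is a unit times a Laurent monomial in the $z_i$. Hence a Laurent monomial in the new equations which has absolute value $1$ is a unit, and so is trivial.
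\end{proof}

Assume that the pair is adapted. A nonzero $h\in\cO_\frc[1/z_1\cdots z_s]$ can be written as $h_0z^\beta+h_1$, where $h_0\in\cO_\frc\setminus(z_1,\dots,z_s)$ and $h_1$ is an $\cO_\frc$-linear combination of monomials that are smaller than $z^\beta$ at $P$. The $z_i$ form a regular sequence generating a prime ideal. So $\beta$ is unique, and $|h|=|z^\beta(P)|$ is a multiplicative norm. We have $|h(P)|\le|h|$, with equality exactly when $h_0$ is a unit.

Therefore the completion $B$, with evaluation at $P$, is a pointed algebra. The norms of its nonzero elements form the group generated by the $|z_i(P)|$. We call $B$ \emph{the algebra at the center of $P$}. The point $P$ is the image under $\pi$ of a $B$-valued point of $\Xb\setminus D$.

\subsection{A Jacobian criterion}\label{sec:Jacobian}
Assume moreover that $k$ is algebraically closed and $\Xb$ has pure dimension $n$. Choose $z_{s+1},\dots,z_n\in\cO_\frc$ so that $dz_1,\dots,dz_n$ is a basis of $\Omega^1_{\cO_\frc/k}$. Put $\omega_i=dz_i/z_i$ for $i\le s$ and $\omega_i=dz_i$ for $i>s$. Let $\partial_1,\dots,\partial_n$ be the dual derivations.

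Call a $k$-derivation $\partial$ \emph{contracting} if $|\partial h|\le|h|$ for all $h$. The $\partial_i$ preserve monomial ideals, so they extend to contracting derivations of $B$ and of $K_B$.

\begin{lem}\label{lem:Jacobian}
Let $\delta_1,\dots,\delta_n$ be contracting derivations of $K$, and put $\Delta=\det\langle P^*\omega_i,\delta_j\rangle$. If $|\Delta|\ge1$, then $\frc$ is the generic point of a stratum, $\pi$ is isometric, and the residue field of $K_B$ is $\kappa(\frc)$.
\end{lem}

\begin{proof}
All entries of the matrix have absolute value at most $1$. Suppose that the residues of $z_{s+1},\dots,z_n$ at $\frc$ satisfy a nonzero polynomial $R$ over $k$, and take $R$ of least degree. As $k$ is perfect, some partial derivative of $R$ has nonzero residue. Since $|\delta_jR(z(P))|\le|R(z(P))|<1$ for every $j$, the rows of the reduced matrix are dependent. This contradicts $|\Delta|\ge1$.

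Thus $\kappa(\frc)$ has transcendence degree at least $n-s$, and $(z_1,\dots,z_s)$ is the maximal ideal of $\cO_\frc$. Every $h_0$ above is then a unit, which gives the remaining assertions.
\end{proof}

\section{Frames}\label{sec:frames}

\subsection{Definitions}
Let $\cO_\infty\subset F$ be the local ring at $\infty$ and $\frm_\infty$ its maximal ideal. Normalize $|c|_\infty=q^{\deg c}$ by $|c|_\infty=\#(A/c)$ for $0\ne c\in A$. Put $\nu=\deg N$ and $Q=q^\nu\ge2$. We assume $n\ge1$.

The scheme $\cM^1_N\otimes k$ is a nonempty finite union of copies of $\Spec k$ \cite{Drinfeld}. Fix one of its points, that is, a rank one module $\psi:A\to k\{\tau\}$ with an isomorphism $\iota:A/N\to\psi[N]\subset k$. Extend $\psi$ to an embedding of $F$ in the skew field $\cD=\bar k((\tau^{-1}))$. For $c\in F^\times$, the leading term of $\psi_c$ has the form $\ell(c)\tau^{\deg c}$. We apply $\psi$ to matrices entrywise.

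Let $\Lambda=A^n$ be the module of row vectors, with standard basis $v_1,\dots,v_n$. Let $\xi$ be a column of variables $\xi_1,\dots,\xi_n$ with real weights $\rho_i>0$. The \emph{weight} $\wt h$ of a polynomial is the largest weight of its monomials. Its \emph{initial form} $\ini h$ is the sum of its terms of that weight. Both notions also apply to elements of $\bigoplus_i\cD\xi_i$, viewed as series in the $\xi_i^{q^j}$ with $j\in\Z$.

\begin{defn}
A \emph{frame} consists of weights $\rho_i$ and matrices $g\in\GL_n(F)$ and $G\in\GL_n(k\{\tau\})$, with the following property. The entries $\eta_i$ of $\eta=\psi(g)^{-1}G\xi$ have weight $\rho_i$, and their initial forms have no common zero in $\bar k^n\setminus\{0\}$.
\end{defn}

Given a frame, set
\[
\lambda(a)=\psi(a)G\xi\in k[\xi]\quad(a\in\Lambda),\qquad
\|a\|=\max_i\,|(ag)_i|_\infty\,\rho_i\quad(a\in F^n).
\]
The map $\lambda$ is $A$-linear, where $A$ acts on the target through $\psi$. Each ball for $\|\cdot\|$ contains only finitely many elements of $\Lambda$.

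Suitable powers of the $\ini\eta_i$ form a homogeneous system of parameters, so the $\ini\eta_i$ are algebraically independent. Since $\lambda(a)=\psi(ag)\eta$, for $a\ne0$ and $ag=(c_1,\dots,c_n)$ we get
\begin{equation}\label{eq:initial}
\wt\lambda(a)=\|a\|,\qquad
\ini\lambda(a)=\sum_{|c_i|_\infty\rho_i=\|a\|}\ell(c_i)\,(\ini\eta_i)^{|c_i|_\infty}.
\end{equation}

\subsection{Coordinates of a lattice}
As $G$ is invertible, any $A$-linear map $\lambda'$ from $\Lambda$ to a $k$-algebra is obtained from $\lambda$ by a unique substitution $\xi\mapsto\xi'$.

\begin{lem}\label{lem:coordinates}
Suppose that $\lambda'$ takes values in a valued field and that $\log|\lambda'(a)|\le\|a\|$ for all $a\in\Lambda$. Then $\log|\xi'_i|\le\rho_i$ for all $i$.
\end{lem}

\begin{proof}
Choose $0\ne c\in A$ such that all $a_j=cv_jg^{-1}$ lie in $\Lambda$. By \eqref{eq:initial}, the polynomials $h_j=\ini\lambda(a_j)$ have no nontrivial common zero. Suppose that $\kappa=\max_i\log|\xi'_i|/\rho_i$ exceeds $1$, and let $i$ attain the maximum.

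Every polynomial satisfies $\log|h(\xi')|\le\kappa\wt h$. For $h=h_j$ the inequality is strict, because $h_j$ differs from $\lambda(a_j)$ by terms of lower weight. A power of $\xi_i$ is a homogeneous combination of the $h_j$, so $\log|\xi'_i|<\kappa\rho_i$. This is a contradiction.
\end{proof}

\subsection{The stabilizer}
The \emph{stabilizer} of the frame is the finite group
\[
W=\{\gamma\in\GL_n(A):\ \gamma\equiv1\bmod N,\ \ \|a\gamma\|=\|a\|\text{ for all }a\}.
\]
It acts faithfully on $k[\xi]$ by $\lambda(a)\mapsto\lambda(a\gamma)$, that is, by $\xi\mapsto G^{-1}\psi(\gamma)G\xi$.

An absolute value on $L=k(\xi)$ is \emph{compatible} with the frame if it is $W$-invariant and $\log|\lambda(a)|=\|a\|$ for all nonzero $a\in\Lambda$. We then write $\Lh$ for the completion and put $K=\Lh^W$. The field $L^W$ is dense in $K$, since $\Lh$ has degree at most $\#W$ over the closure of $L^W$.

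\section{Tate uniformization over pointed algebras}\label{sec:Tate}

Fix a frame and a compatible absolute value.

\subsection{The point attached to a frame}
The product
\[
e^0(T)=T\prod_{0\ne a\in N\Lambda}\bigl(1-T/\lambda(a)\bigr)
\]
is an $\F_q$-linear entire series. There is a Drinfeld module $\phi^0$ of rank $n+1=d$ with $e^0\psi_c=\phi^0_ce^0$ for all $c\in A$. This is the construction of \cite[Prop.~7.2]{Drinfeld}, which works over any complete valued field. The formula
\[
\mu^0(c,a)=e^0\bigl(\iota(c)+\lambda(a)\bigr),\qquad(c,a)\in A/N\oplus\Lambda/N\Lambda,
\]
defines a level $N$ structure. All these objects are fixed by $W$, so we obtain a point
\[
P=(\phi^0,\mu^0)\in X(K).
\]

We have $|\mu^0(c,0)|=1$ for $c\ne0$. For $a\notin N\Lambda$ we have $|\mu^0(c,a)|>1$, as one sees from the product by taking $a$ of least norm in its class.

\subsection{Lifting the lattice}
The first two steps of the next proof follow Drinfeld's proof of \cite[Prop.~7.2]{Drinfeld}. The third step uses the level structure to show that the Newton polygon of the exponential does not vary.

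\begin{prop}\label{prop:Tate}
Let $(B,\pi)$ be a pointed algebra over $K$ such that $P$ is the image of a point of $X(B)$. Then there are a connected finite \'etale Galois $B$-algebra $B'$, an extension $\pi:B'\to\Lh$, and $\xi'\in B'^n$ with the following properties.
\begin{enumerate}
\item $\pi(\xi')=\xi$.
\item Each element of $\mathrm{Gal}(B'/B)$ transforms $\xi'$ by the substitution attached to some element of $W$. In particular, $h(\xi')\in B$ for $h\in k[\xi]^W$.
\item Under every $B$-homomorphism $B'\to\overline{K_B}$, one has $\log|\xi'_i|\le\rho_i$.
\end{enumerate}
\end{prop}

\begin{proof}
For an entire series $h=\sum h_iT^i$, put $|h|_r=\max_i|h_i|r^i$. For nonzero additive series one has $|h\circ h'|_r=|h|_{|h'|_r}$.

\emph{Step 1: the exponential.}
Let $(\phi,\mu)$ be the given point of $X(B)$, with the coordinate in which $\mu(1,0)=1$. The nonzero $N$-torsion points are units of $B$, so they have the same norms as at $P$. Let $\varpi^{-1}$ be one of least norm greater than $1$. The ring $B^\circ$ is $\varpi$-adically complete.

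We have $\phi_N=NT\prod_{\mu\ne0}(1-T/\mu)$, and hence $|\phi_N|_r=|\phi^0_N|_r$. This number is $1$ for $r=1$ and exceeds $r$ for $r>1$. Since $\phi_c$ commutes with $\phi_N$, the number $r=|\phi_c|_1$ satisfies $|\phi_N|_r=r$. So $\phi$ is defined over $B^\circ$. Modulo $\varpi$, the polynomial $\phi_N$ has $\tau$-degree $\nu$ and invertible leading coefficient.

We recall \cite[Prop.~5.2]{Drinfeld}. Suppose that the coefficient of $\tau^\nu$ in a twisted polynomial is invertible and the higher coefficients are nilpotent. Then conjugation by a unique $1+\sum_{i\ge1}e_i\tau^i$, with nilpotent $e_i$, reduces its degree to $\nu$. Applying this modulo the powers of $\varpi$, we obtain a unique
\[
e=1+\sum_{i\ge1}e_i\tau^i,\qquad|e_i|<1,\quad e_i\to0,
\]
such that $\psi'_N=e^{-1}\phi_Ne$ has degree $\nu$.

Put $\psi'_c=e^{-1}\phi_ce$. Its leading coefficient $l$ modulo $\varpi^j$ is a unit multiple of $l^Q$, because $\psi'_c$ commutes with $\psi'_N$. As $B^\circ$ is local, $l$ is a unit. Thus $\psi'$ is a Drinfeld module of rank one over $B^\circ$, with level structure $e^{-1}\mu(c,0)$.

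The corresponding morphism $\Spec B^\circ\to\cM^1_N\otimes k$ is constant. By the uniqueness of $e$, applied over $K$, its value is $(\psi,\iota)$. After rescaling the coordinate by a unit of $B^\circ$, we therefore have
\[
e\psi_c=\phi_ce,\qquad\pi(e)=e^0,\qquad\pi(\mu)=\mu^0 .
\]

\emph{Step 2: the series $e$ is entire.}
Put $m_i=\max_{j\ge i}|e_j|$. Let $i>n\nu$ with $m_i>0$, and let $i'\ge i$ be the last index with $|e_{i'}|=m_i$. The coefficient of $\tau^{i'+\nu}$ in $e\psi_N$ has norm $m_i$. The same coefficient of $\phi_Ne$ is a $B^\circ$-linear combination of the $e_{i'+\nu-j}^{q^j}$ for $0\le j\le d\nu$, and the terms with $j\le\nu$ have norm less than $m_i$. Hence
\[
m_i^{1/q^i}\le\max_{1\le j\le n\nu}\bigl(m_{i-j}^{1/q^{i-j}}\bigr)^Q .
\]
Since $m_i<1$ for all $i\ge1$, it follows that $m_i^{1/q^i}\to0$.

\emph{Step 3: the lattice is a local system.}
Both $|e|_r$ and $|e^0|_r$ equal $r$ on some interval $[1,r_0]$ with $r_0>1$. For $r\ge1$ we have $|e|_{r^Q}=|\phi_N|_{|e|_r}$, and the same recursion holds for $e^0$. Therefore $|e|_r=|e^0|_r$ for all $r\ge1$.

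For $r>1$ outside a discrete set, each series $e-\mu(0,a)$ thus has a strictly dominant term at radius $r$, and $\pi$ preserves the norm of its coefficient. That coefficient is a unit, since $B$ is a pointed algebra. By Weierstrass division,
\[
\cZ_r=\coprod_{a\in\Lambda/N\Lambda}\Spec B\langle T/r\rangle/(e-\mu(0,a))
\]
is finite and free over $B$, and its formation commutes with $\pi$ and with $B\to K_B$. It is \'etale because $de/dT=1$. Its geometric fiber at $\pi$ is $\{\lambda(a):\|a\|\le\log r\}$.

The union of the $\cZ_r$ is an $A$-module under $\psi$, and it maps linearly to the constant module $\Lambda/N\Lambda$. So the \'etale fundamental group of $\Spec B$ acts on the fiber $\Lambda$ by automorphisms that are $A$-linear, trivial modulo $N$, and norm preserving. That is, it acts through $W$.

Let $B'$ be the pointed Galois cover defined by the kernel of this action. Each $a\in\Lambda$ gives a section $\lambda'(a)\in B'$, and these sections generate $B'$ over $B$. Let $\xi'$ be the coordinates of $\lambda'$. Then (1) and (2) hold by construction. Since $\lambda'(a)$ is a section of $\cZ_r$ whenever $\log r>\|a\|$, Lemma~\ref{lem:coordinates} gives (3).
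\end{proof}

\begin{cor}\label{cor:dense}
The residue field of $X$ at the image of $P$ is dense in $K$.
\end{cor}

\begin{proof}
Apply the proposition to the closure $B$ of this field. By (1) and (2), $B$ contains $k[\xi]^W$, and hence $L^W$.
\end{proof}

\section{Failure of the Euclidean algorithm}\label{sec:Euclid}

In this section $n\ge2$ and $A\not\cong\F_q[T]$. The second condition says that $(g_C,\deg\infty)\ne(0,1)$. So
\[
F/(A+\frm_\infty)=H^1(C,\cO_C(-\infty))
\]
has dimension $g_C+\deg\infty-1>0$.

\subsection{The frame}
For $\theta\in F$, write $\psi_\theta=\theta_++\theta_-$, where $\theta_+$ is a polynomial in $\tau$ and $\theta_-$ has negative degree. If $\theta=a/a'$, then $\theta_+$ is the quotient in the right division of $\psi_a$ by $\psi_{a'}$. So it lies in $k\{\tau\}$.

\begin{lem}\label{lem:theta}
There is $\theta\in F$ such that $\theta_-\ne0$ and the leading term of $\theta_-$ is not that of any $\psi_c$ with $c\in F^\times$.
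\end{lem}

\begin{proof}
Start with $\theta\notin A+\frm_\infty$. If $\theta_-$ has the same leading term as $\psi_c$, then $c\in\frm_\infty$. Replacing $\theta$ by $\theta-c$ keeps $\theta_+$ and lowers the degree of $\theta_-$.

Suppose this process reaches $\theta_-=0$ or never stops. Then $\theta_+$ lies in the closure of $\psi(F)$, so it is an endomorphism of $\psi$. As $\psi$ has rank one, $\theta_+=\psi_a$ for some $a\in A$. Then $\theta-a\in\frm_\infty$, a contradiction.
\end{proof}

Fix such a $\theta$, and let $h_0\tau^{-j}$ be the leading term of $\theta_-$, so that $j\ge1$. With $E_{12}$ the matrix unit, put
\[
g=1+\theta E_{12},\qquad G=1+\theta_+E_{12},\qquad\rho_1=1,\qquad\rho_2=q^j .
\]
Choose $\rho_3,\dots,\rho_n$ in the interval $(q^j,2q^j)$ so that $1,\rho_3,\dots,\rho_n$ are linearly independent over $\Q$. Then $\eta_1=\xi_1-\theta_-\xi_2$ has initial form $\xi_1-h_0\xi_2^{1/q^j}$, and $\eta_i=\xi_i$ for $i\ge2$. So this is a frame.

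\begin{prop}\label{prop:Euclid}
For $0\ne a\in\Lambda$, the polynomial $\ini\lambda(a)$ is not divisible by $\xi_1$. The stabilizer $W$ is trivial.
\end{prop}

\begin{proof}
If an index $i\ge3$ occurs in the sum \eqref{eq:initial}, it is the only index that occurs. Otherwise, setting $\xi_1=0$ in that sum leaves the leading term of $-\psi_{c_1}\theta_-\xi_2$, or that of $\psi_{c_2}\xi_2$, or their sum. These two terms cancel only if $\theta_-$ has the leading term of $\psi_{c_2/c_1}$, which Lemma~\ref{lem:theta} excludes. This proves the first assertion. It also shows that $\|a\|\ge q^j$ for $0\ne a\in\Lambda$.

Let $1+Nu\in W$. Then $\|au\|\le\|a\|/2$ for all $a\in F^n$. For $i\ge2$ this gives $\|v_iu\|<q^j$, so $v_iu=0$. Then $v_1u=(v_1-\theta v_2)u$ has norm at most $1/2$, so it vanishes too.
\end{proof}

Give $L$ the compatible absolute value with $\log|h|=\wt h$ for polynomials $h$. We obtain $K=\Lh$ and $P\in X(K)$.

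\subsection{The order along $\xi_1=0$}\label{sec:chi}
Put $t=\xi_1^{q^j}/\xi_2$. Let $\cK\supset K$ be the completion of $k((t))(\xi_1,\xi_3,\dots,\xi_n)$ for the absolute value that is trivial on $k((t))$ and has $\log|\xi_i|=\rho_i$. Every element of $\cK$ has a unique formal expansion in Laurent monomials in $\xi_1,\dots,\xi_n$.

For $h\ne0$, let $\chi(h)$ be the least exponent of $\xi_1$ in the initial form of $h$. Then $\chi:\cK^\times\to\Z$ is a homomorphism. The monomials of weight $1$ are the $\xi_1t^i$, so
\begin{equation}\label{eq:chi}
\log|h|=1\ \Longrightarrow\ \chi(h)\equiv1\pmod{q^j}.
\end{equation}

Let $\cV\subset\cK$ be the valuation ring of those $h$ with $|h|\le1$ whose residue in $k((t))$ lies in $k[[t]]$. Then $\chi(\cV^\times)=0$. Let $\cR\subset\cK$ be the closed subring of series with no negative power of $\xi_1$. A nonzero $h\in\cR$ is a unit of $\cR$ if and only if $\chi(h)=0$.

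Put $\cR^\circ=\cR\cap\cV=\{h\in\cR:|h|\le1\}$. Both $\cR^\circ$ and $\cV$ are complete, and both reduce to $k[[t]]$ modulo the elements of absolute value less than $1$. So $\cR^\circ\subset\cV$ is a local inclusion of strictly henselian local rings with residue field $k$.

\begin{lem}\label{lem:R}
The point $P$ comes from $X(\cR)$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:Euclid}, every nonzero $\iota(c)+\lambda(a)$ is a unit of $\cR$. Hence $e^0$ and $\phi^0_c=e^0\psi_c(e^0)^{-1}$ have coefficients in $\cR$. The nonzero $\mu^0(c,a)$ are convergent products of units, so they are units. Thus the leading coefficient of $\phi^0_N$ is a unit. The same then holds for each $\phi^0_c$ with $c\ne0$, since it commutes with $\phi^0_N$.
\end{proof}

\section{Frames with prescribed stabilizer}\label{sec:stabilizer}

In this section and the next, $k$ is algebraically closed and $2g_C-2+\deg\infty>0$. Thus $g_C\ge1$ or $\deg\infty\ge3$.

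Let $Z\subset\PP^b$ be an integral hypersurface over $\overline\F_q$ of degree at least $2$. Every polynomial over a field is the determinant of a matrix of affine linear forms \cite{Valiant}. Apply this to the product of the conjugates of an affine equation of $Z$, and homogenize. We get an $m\times m$ matrix $M$ of linear forms in $x_0,\dots,x_b$ over $\F_q$ such that $\det M\ne0$ and $o=\ord_Z\det M\ge1$.

\subsection{A flag with only scalar endomorphisms}
Endomorphisms act on the right. ``Integral'' means that the entries lie in $\cO_\infty$.

\begin{lem}\label{lem:brick}
There are a finite-dimensional $\F_q$-vector space $E=E_1\oplus\dots\oplus E_r$, with $r\ge2$, $\dim E_1\ge m$ and $\dim E_r=1$, and an element $g_E\in\GL(F\otimes E)$, both independent of $N$ and $k$, with the following properties.
\begin{enumerate}
\item $\psi(g_E)=G_EH_E$, where $G_E$ is invertible over $k\{\tau\}$ and the entries of $H_E-1$ have negative degree.
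\item Let $u\in\End_A(A\otimes E)$. If $g_E^{-1}ug_E$ is integral and preserves the flag $E_1\subset E_1\oplus E_2\subset\cdots$ modulo $\frm_\infty$, then $u\in\F_q$.
\item For some $a^*\in E$, the vector $a^*g_E$ is integral and its $E_r$-coordinate is a unit of $\cO_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The case $g_C\ge1$.} We use an iterated extension of $\cO_C$, as in Atiyah's bundles on an elliptic curve. Choose $\theta\in F\setminus(A+\cO_\infty)$. Let $E=\F_q[\epsilon]/(\epsilon^{m+1})$, $E_1=\langle1,\dots,\epsilon^{m-1}\rangle$ and $E_2=\langle\epsilon^m\rangle$. Let $g_E$ be multiplication by $1+\theta\epsilon$. This matrix is unitriangular, so (1) can be solved one diagonal at a time, using $\cD=k\{\tau\}\oplus\tau^{-1}k[[\tau^{-1}]]$. For (3), take $a^*=\epsilon^m$.

For (2), let $u\ne0$ and $u'=g_E^{-1}ug_E$. Consider the commuting nilpotent operators $l(u)=\epsilon u$ and $\ad(u)=u\epsilon-\epsilon u$. We have
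\[
u'=u+\theta(1+\theta l)^{-1}\ad(u).
\]
Let $j$ be maximal with $\ad^ju\ne0$. Then $\ad^ju=\ad^ju'$ has entries in $A\cap\cO_\infty=\F_q$. If $j\ge1$, take $i$ maximal with $l^i\ad^ju\ne0$. Then
\[
l^i\ad^{j-1}(u'-u)=\theta\,l^i\ad^ju,
\]
which forces $\theta\in A+\cO_\infty$. So $j=0$, and $u$ is multiplication by some $\sum c_i\epsilon^i$ with $c_i\in\F_q$. For $i\ge1$, the coefficient of $\epsilon^m$ in $\epsilon^{m-i}u$ is $c_i$. As $u=u'$ preserves $E_1$, it is a scalar.

\emph{The case $\deg\infty\ge3$.} Choose $\theta\in\kappa(\infty)$ with $1,\theta,\theta^2$ linearly independent over $\F_q$. Start with $E=\F_q$ and the trivial flag. Given a flag in $\kappa(\infty)\otimes E$, define one in $\kappa(\infty)\otimes E^2$ as its inverse image under $(v,v')\mapsto v'-\theta v$. The first step of the new flag is $\{(v,\theta v)\}$.

An $\F_q$-rational endomorphism $(u_{ij})$ of $E^2$ that preserves this step satisfies $u_{12}+\theta u_{22}=\theta u_{11}+\theta^2u_{21}$. So it equals $u_{11}\oplus u_{11}$. By induction, the only $\F_q$-rational endomorphisms that preserve the whole flag are the scalars. The graded pieces have dimensions $2^i,\dots,2,1,1$, and we stop when $2^i\ge m$.

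Decompose $E$ with these dimensions. Choose $g_E\in\GL(\cO_\infty\otimes E)$ whose reduction carries our flag to the standard one. For (1), let $G_E$ be the constant term of $\psi(g_E)$. In (2), $u$ is integral, hence $\F_q$-rational, and it preserves our flag. For (3), take any $a^*\in E$ outside the hyperplane of our flag.
\end{proof}

\subsection{The frame}
Let $U_1$ be an $\F_q$-vector space with basis $u_1,\dots,u_m$, and let $U_2$ be the space of linear forms in $x_0,\dots,x_b$ over $\F_q$. Assume
\begin{equation}\label{eq:rank}
n\ge(m+b+1)\dim E .
\end{equation}
Put $V_1=U_1\otimes E$ and $V_2=U_2\otimes E$, and choose $V_0$ so that $V=V_1\oplus V_2\oplus V_0$ has dimension $n$. We take $\Lambda=A\otimes V$.

A column $w\in\F_q^m$ defines a map $U_1\to U_2$ by $u_i\mapsto(Mw)_i$. Let $\tilde w\in\End(V)$ be its tensor product with $1_E$, extended by zero on $V_2\oplus V_0$. Choose independent vectors $\epsilon_1,\dots,\epsilon_m\in E_1$. Let $R_1$ be the line spanned by $\sum u_i\otimes\epsilon_i$, and put $R_2=\sum_wR_1\tilde w$. For a linear map $u_0:U_1\to U_2$, we then have
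\begin{equation}\label{eq:Kronecker}
R_1(u_0\otimes1)\subset R_2\iff u_0\otimes1=\tilde w|_{V_1}\text{ for some }w .
\end{equation}

We choose the basis $v_1,\dots,v_n$ of $V$ as a union of bases of the following subspaces, which we call \emph{layers} and order as listed:
\[
R_2,\ R_1,\ R_2',\ R_1',\ \ U_2\otimes E_2,\ U_1\otimes E_2,\ \dots,\ U_2\otimes E_r,\ U_1\otimes E_r,\ \ V_0 .
\]
Here $R_i'$ is a complement of $R_i$ in $U_i\otimes E_1$. In $U_2\otimes E_r$ and $U_1\otimes E_r$ we use the given bases of $U_2$ and $U_1$, tensored with a generator of $E_r$. The corresponding variables $\xi_i$ will also be written $x_0,\dots,x_b$ and $y_1,\dots,y_m$.

Choose a small $\beta\in(0,1/4)$ and real numbers $\sigma_i\in[1,3/2]$ as follows.
\begin{itemize}
\item On $U_2\otimes E_r$, all $\sigma_i$ equal one number $\sigma$. On $U_1\otimes E_r$, they lie in $[\sigma+\beta,\sigma+\frac54\beta]$.
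\item For any other pair of distinct layers, the values on the later layer exceed those on the earlier layer by at least $2\beta$.
\item The number $\sigma$ and the $\sigma_i$ outside $U_2\otimes E_r$ are linearly independent over $\Q$.
\end{itemize}
Put $\rho_i=Q\sigma_i$ if $v_i\in V_1$, and $\rho_i=\sigma_i$ otherwise.

Let $g,G,H$ be $1\otimes g_E$, $1\otimes G_E$, $1\otimes H_E$ on $V_1$ and $V_2$, and the identity on $V_0$. Then $\eta=H^{-1}\xi$. Within each of $V_0,V_1,V_2$, the ratios of the weights are less than $q$. So $\ini\eta_i=\xi_i$, and we have a frame.

\begin{prop}\label{prop:stabilizer}
The stabilizer is $W=\{1+N\tilde w:w\in\F_q^m\}\cong\F_q^m$.
\end{prop}

\begin{proof}
Let $1+Nu\in W$ and put $u'=g^{-1}ug$. Then $Q\,|u'_{ij}|_\infty\,\rho_j\le\rho_i$. So $u'$ is integral. Moreover $u'_{ij}\in\frm_\infty$, unless $v_i\in V_1$ and $v_j$ is a vector of $V_2$ in an earlier layer.

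The matrix $G^{-1}\psi(u)G=H\psi(u')H^{-1}$ has polynomial entries. Its blocks other than $V_1\to V_2$ have negative degree, so they vanish, and so do the corresponding blocks of $u$. The remaining block of $u$ is an array of endomorphisms of $A\otimes E$, and Lemma~\ref{lem:brick}(2) applies to each of them. Thus $u=u'=u_0\otimes1$, with $u_0$ defined over $\F_q$. It sends $R_1$ into $R_2$, so $u=\tilde w$ by \eqref{eq:Kronecker}.

Conversely, $\tilde w$ commutes with $g$ and sends each layer of $V_1$ into earlier layers of $V_2$. Hence the mutually inverse maps $1\pm N\tilde w$ do not increase the norm.
\end{proof}

\subsection{The action on coordinates}
Since $\tilde w$ commutes with $G$, the element $1+N\tilde w$ acts by $\xi\mapsto\xi+\tilde w\zeta$, where
\[
\zeta=G^{-1}\psi_NG\xi=H\psi_NH^{-1}\xi .
\]
For $v_j\in V_2$, the difference $\zeta_j-\ell(N)\xi_j^Q$ is a polynomial of degree at most $Q/q$ in the variables of $V_2$. So it has weight at most $\frac34Q$.

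Call the variables of $V_1$ \emph{moving} and the others \emph{fixed}. A moving variable is transformed by $\xi_i\mapsto\xi_i+M_iw$, where $M_i$ is a row of polynomials in the fixed variables. The rows belonging to $y_1,\dots,y_m$ form a matrix
\begin{equation}\label{eq:top}
\Mt=\ell(N)\,M(x_0^Q,\dots,x_b^Q)+(\text{terms of weight}\le\tfrac34Q).
\end{equation}
For the other moving variables,
\begin{equation}\label{eq:lower}
\text{the entries of }M_i\text{ have weight at most }\rho_i-2Q\beta .
\end{equation}

\section{Invariants and the volume form}\label{sec:volume}

\subsection{The absolute value}
Put $t_i=x_i/x_0$, and let $f(t_1,\dots,t_b)$ be an irreducible equation of $Z$. We may assume that $f_b=\partial f/\partial t_b$ is nonzero. Choose $\alpha>0$ with $o\alpha<\beta/4$, outside the $\Q$-span of the weights.

On $k(t)$, set $\log|h|=-\alpha\ord_Zh$. Extend this to $L$ as the Gauss norm with $\log|\xi_i|=\rho_i$ for $i\in I$, where $I$ indexes the variables other than $x_1,\dots,x_b$.

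Polynomials satisfy $\log|h|\le\wt h$. By \eqref{eq:initial}, $\ini\lambda(a)$ is a constant times a power of one variable, or a power of a nonzero linear form in $x_0,\dots,x_b$. Since $Z$ is not a hyperplane, $\log|\lambda(a)|=\|a\|$. Also $|M_iw|<|\xi_i|$ for each moving variable, so $W$ acts by isometries. The absolute value is therefore compatible, and we obtain $P\in X(K)$.

Let $a_j=x_j\otimes a^*\in\Lambda$ for $0\le j\le b$, and let $\mu_j$ be the torsion section on $X$ with index $(0,a_j)$. By Lemma~\ref{lem:brick}(3), $\ini\lambda(a_j)$ is $x_j$ times a nonzero constant independent of $j$. Nonzero elements of $N\Lambda$ have norm at least $2>\sigma$. The product formula for $e^0$ now gives
\begin{equation}\label{eq:torsion}
|(\mu_j/\mu_0)(P)-t_j|<1\qquad(1\le j\le b).
\end{equation}

\subsection{Invariants}
The column $\vartheta=\Mt^{-1}y$ is transformed by $\vartheta\mapsto\vartheta+w$. Write $(q)$ for the entrywise $q$-th power. The following elements are invariant:
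\[
\Xi_i=
\begin{cases}
\xi_i^q-M_i^{(q)}\vartheta&\text{if $\xi_i$ is one of }y_1,\dots,y_m,\\
\xi_i-M_i\vartheta&\text{if $\xi_i$ is another moving variable},\\
\xi_i&\text{if $\xi_i$ is fixed}.
\end{cases}
\]
The invariants of the first kind are the entries of $\Mt^{(q)}(\vartheta^{(q)}-\vartheta)$. So $L=k(\Xi)(\vartheta)$ has degree at most $q^m$ over $k(\Xi)$, and $L^W=k(\Xi)$.

Let $\xi'$ be an $n$-tuple in a valued field over $k$, and let $0\le\alpha'\le\alpha$. We say that $\xi'$ has \emph{type $\alpha'$} if
\begin{itemize}
\item $\log|\xi'_i|\le\rho_i$ for all $i$, with equality for the fixed variables;
\item $\log|h(t')|=-\alpha'\ord_Zh$ for all nonzero $h\in k[t]$.
\end{itemize}
The tuple $\xi$ itself has type $\alpha$.

\begin{lem}\label{lem:estimate}
At a tuple of type $\alpha'$, we have $\log|\det\Mt|=Q(m\sigma-o\alpha')$. Moreover, $\log|\Xi_i-\xi_i^q|<q\rho_i$ for the variables $y_1,\dots,y_m$, and $\log|\Xi_i-\xi_i|<\rho_i$ for the other variables.
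\end{lem}

\begin{proof}
By \eqref{eq:top}, $\det\Mt$ differs from $\ell(N)^m(\det M)^Q$ by terms of weight at most $Q(m\sigma-\frac14)$. As $o\alpha'<\frac14$, the first assertion follows. By Cramer's rule,
\[
\log|\vartheta_j|\le Q(\tfrac54\beta+o\alpha')<\tfrac32Q\beta .
\]
For the variables $y_1,\dots,y_m$, we deduce
\[
\log|M_i^{(q)}\vartheta|<Q(q\sigma+\tfrac32\beta)<qQ(\sigma+\beta)\le q\rho_i .
\]
For the other moving variables, use \eqref{eq:lower}.
\end{proof}

At $\xi$, the lemma shows that $\log|\Xi_i|$ is $q\rho_i$ or $\rho_i$. Hence $\alpha$ and the $\log|\Xi_i|$ for $i\in I$ are linearly independent over $\Q$. So $L^W=k(t)(\Xi_i:i\in I)$ carries a Gauss norm over $k(t)$, and
\begin{equation}\label{eq:residue}
K\text{ has residue field }k(Z)\text{ and a value group of rational rank }n-b+1 .
\end{equation}

\subsection{The volume form}
Put
\[
\Omega=dt_1\wedge\dots\wedge dt_{b-1}\wedge\frac{df}{f}\wedge\bigwedge_{i\in I}\frac{d\Xi_i}{\Xi_i},
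\]
and let $\delta_1,\dots,\delta_n$ be the derivations of $L^W$ dual to these $n$ factors. The functions $t_1,\dots,t_{b-1},f$ are \'etale coordinates on $\PP^b$ at the generic point of $Z$. So the $\delta_j$ are contracting on $k(t)$, and hence on its Gauss extension $L^W$. They extend to contracting derivations of $K$, and then uniquely to derivations of $\Lh$.

\begin{prop}\label{prop:volume}
We have $d\xi_1\wedge\dots\wedge d\xi_n=\Phi\,\Omega$, where
\[
\Phi=\pm\,x_0^b\,f\,f_b^{-1}\,(\det\Mt)^{1-q}\prod_{i\in I}\Xi_i .
\]
If $\xi'$ has type $\alpha'$, then $|\Phi(\xi')|\le|\Phi(\xi)|$.
\end{prop}

\begin{proof}
The Jacobian matrix of $\Xi$ with respect to $\xi$ is block triangular. Its diagonal blocks are identity matrices and $-\Mt^{(q)}\Mt^{-1}$, so its determinant is $\pm(\det\Mt)^{q-1}$. Also
\[
dx_0\wedge\dots\wedge dx_b=x_0^b\,f_b^{-1}\,dx_0\wedge dt_1\wedge\dots\wedge dt_{b-1}\wedge df .
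\]
This gives the formula. By Lemma~\ref{lem:estimate}, there is a constant $c_0$ such that
\[
\log|\Phi(\xi')|\le c_0+\alpha'\bigl((q-1)Qo-1\bigr),
\]
with equality for $\xi'=\xi$ and $\alpha'=\alpha$. The coefficient of $\alpha'$ is positive.
\end{proof}

\section{Proof of Main Theorems}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:A}: existence}
Over a valuation ring, a Drinfeld module with level $N$ structure extends as soon as all ratios of nonzero $N$-torsion points are units. So these ratios define a proper affine, hence finite, morphism from $\cM^d_N$ to a torus.

For $d=1$ there is nothing to prove. For $d=2$, take the regular completion of the curve $X$. At each boundary point some ratio has nonzero order, so (a) holds.

For $A=\F_q[T]$, the moduli space of log Drinfeld modules is proper and log smooth over $A[1/N]$ \cite[Thms.~1.3.5, 1.3.6(1)]{FKS}. By \cite[Thm.~1.3.7]{FKS}, on normal schemes it classifies the generalized Drinfeld modules whose torsion points have locally comparable poles. It is therefore the normalization in $\cM^d_N$ of the product of projective lines that compactifies the torus above. So its fiber over $k$ satisfies (b).

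\subsection{Proof of Theorem~\ref{thm:A}: non-existence}
Let $A\not\cong\F_q[T]$ and $d\ge3$, and let $\Xb$ be a log regular compactification of $X$. We use the notation of Section~\ref{sec:Euclid}. By Lemma~\ref{lem:adapted}, there is a composite of log blow-ups $\Xb'\to\Xb$ whose source is an snc pair adapted to $P$.

By properness, $P$ extends to morphisms $\Spec\cV\to\Xb'\to\Xb$. Let $\frc'$ and $\frc$ be the images of the closed point. As $\cV$ is strictly henselian, we get homomorphisms $\cO^{\mathrm{sh}}_\frc\to\cV$ and $\sM^\gp_{\bar\frc}\to\cK^\times$. We claim that
\begin{equation}\label{eq:claim}
\chi\text{ does not vanish on the image of }\sM^\gp_{\bar\frc}.
\end{equation}

The center of $P$ on $\Xb'$ is a generization of $\frc'$. So the equations $z_1,\dots,z_s$ of Section~\ref{sec:center} may be taken among the boundary equations at $\frc'$. Apply Proposition~\ref{prop:Tate} to the algebra $B$ at this center. Since $W$ is trivial, $\xi'_1\in B$, and
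\[
1=\log|\pi(\xi'_1)|\le\log|\xi'_1|\le1 .
\]
Hence some Laurent monomial $z^\beta$ has $\log|z^\beta(P)|=1$. By \eqref{eq:chi}, $\chi(z^\beta(P))\ne0$. Log blow-ups are surjective on $\sM^\gp/\cO^\times$, so $z^\beta(P)$ lies in the image of $\sM^\gp_{\bar\frc}$ up to a unit of $\cV$. This proves \eqref{eq:claim}.

By Lemma~\ref{lem:R}, $\chi$ vanishes on the image of $\cO(X)^\times$. It also vanishes on $\cV^\times$. So \eqref{eq:claim} shows that (a) fails at $\frc$.

Suppose that an affine open subscheme $U$ contains $X$ and $\frc$. By Lemma~\ref{lem:R}, the map $\cO(U)\to\cK$ has its image in $\cR\cap\cV=\cR^\circ$. So $\cO^{\mathrm{sh}}_\frc\to\cV$ factors through the strictly henselian ring $\cR^\circ$. Elements of $\sM_{\bar\frc}$ are invertible over $X$, and $\Spec\cR$ maps into $X$. They therefore map to units of $\cR$, on which $\chi$ vanishes. This contradicts \eqref{eq:claim}. So (b) also fails at $\frc$, and $\Xb$ is not toroidal. \qed

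\subsection{Proof of Theorem~\ref{thm:B}}

\subsubsection{Reduction to a hypersurface}
After blowing up $Y_0$, we may assume that it is the support of an effective Cartier divisor. Choose a very ample line bundle of degree at least $2$ with a nonzero section $x_0$ vanishing on $Y_0$. Put $b=\dim Y+1$ and choose general sections $x_1,\dots,x_b$. They define a finite birational morphism from $Y$ onto a hypersurface $Z\subset\PP^b$ of degree at least $2$.

Apply Sections~\ref{sec:stabilizer} and~\ref{sec:volume} to $Z$. By \eqref{eq:rank}, this is possible for all
\[
d\ge d_0=(m+b+1)\dim E+1 .
\]
By Corollary~\ref{cor:dense}, \eqref{eq:residue} and Abhyankar's inequality, the residue field of $X$ at the image of $P$ has transcendence degree at least $(b-1)+(n-b+1)=n$. So $P$ lies over a generic point of $X$, and it lifts to any normal crossings model $(\Xb,D)$.

By Lemma~\ref{lem:adapted}, we may assume that the model is adapted to $P$ and that $(\mu_0:\dots:\mu_b)$ is a morphism $\Xb\to\PP^b_k$. Let $\frc$ be the center of $P$ and $B$ the algebra at the center. Let $B'$ and $\xi'$ be given by Proposition~\ref{prop:Tate}, and fix a $B$-homomorphism $B'\to\overline{K_B}$.

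\subsubsection{The type of $\xi'$}
A fixed variable is $W$-invariant, so its value $\xi'_i$ lies in $B$. As $\pi$ does not increase norms, $\log|\xi'_i|=\rho_i$. Likewise, a nonzero form $h$ of degree $j$ in $x_0,\dots,x_b$ satisfies
\[
j\sigma-\alpha\ord_Zh=\log|\pi(h(x'))|\le\log|h(x')|\le j\sigma .
\]
Apply this to the equation of $Z$ and to the forms prime to it. We see that $\xi'$ has type $\alpha'$ for some $\alpha'\in[0,\alpha]$.

\subsubsection{The center is the generic point of a stratum}
The derivations $\partial_j$ of Section~\ref{sec:Jacobian} extend uniquely to $B'$ and commute with the Galois group. Put $J=\det(\partial_j\xi'_i)$. The elements of $W$ act by substitutions with Jacobian determinant $1$. So $J$ is Galois invariant and lies in $B$.

The polynomials $\det\Mt\cdot\Xi_i$ are $W$-invariant. Their values at $\xi'$ lie in $B$ and have nonzero images under $\pi$. So the $\Xi_i(\xi')$ are nonzero elements of $K_B$, as are the $t'_i$ and $f(t')$. Evaluate the identity of Proposition~\ref{prop:volume} at $\xi'$ on $\partial_1,\dots,\partial_n$. These derivations are contracting on $K_B$, so
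\begin{equation}\label{eq:upper}
|J|\le|\Phi(\xi')|\le|\Phi(\xi)| .
\end{equation}

On the other hand, the chain rule
\[
\delta_j(\pi(h))=\sum_i\pi(\partial_ih)\,\langle P^*\omega_i,\delta_j\rangle
\]
holds on $\cO_\frc[1/z_1\cdots z_s]$. It extends to $B$ by continuity, and to $B'$ because $B'$ is \'etale over $B$. Taking $h=\xi'_1,\dots,\xi'_n$, we get
\[
\Phi(\xi)=\det(\delta_j\xi_i)=\pi(J)\,\Delta .
\]
Since $|\pi(J)|\le|J|$, inequality \eqref{eq:upper} gives $|\Delta|\ge1$.

By Lemma~\ref{lem:Jacobian}, $\frc$ is the generic point of a stratum $S$ and $\pi$ is isometric. By Corollary~\ref{cor:dense}, $\pi$ identifies $K_B$ with $K$. So $k(S)=k(Z)$ by \eqref{eq:residue}.

\subsubsection{Conclusion}
By \eqref{eq:torsion}, the morphism $(\mu_0:\dots:\mu_b)$ maps $S$ birationally onto $Z_k$. As $S$ is normal and $Y_k\to Z_k$ is finite and birational, this map lifts to a birational morphism $S\to Y_k$.

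The functions $\mu_j/\mu_0$ are units outside $D$ and at $\frc$. So the inverse image of $\{x_0=0\}$ in $S$ lies in the components of $D$ that do not contain $S$. These components cut out a strict normal crossings divisor on $S$. The inverse image of $Y_0$ is the support of a Cartier divisor contained in it, and is therefore a strict normal crossings divisor. \qed

\subsection{Proof of Corollary~\ref{cor:C}}
Assume (1). Theorem~\ref{thm:B} gives a morphism $S\to Y_k$ with the required properties. Spread it out over a finitely generated $\overline\F_q$-subalgebra of $k$, and specialize at a general closed point. This gives (2).

Assume (2), and take $k=\overline\F_q$. Apply (2) to a projective closure of each connected component of $X$, with $Y_0$ its boundary. The disjoint union of the results is a normal crossings model of $X$. \qed

\end{document}
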